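\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,scale={0.72,0.76},marginratio={1:1}]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathrm P}
\newcommand{\bE}{\mathrm E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
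\newcommand{\ind}{\mathsf 1}
\newcommand{\bq}{\bar q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title[The simple random walk among free field traps]{The survival exponent of a simple random walk among planar Gaussian free field traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple random walk on $\Z^2$ is killed with a fixed probability whenever it visits a trap. The traps are the sites where an independent Gaussian free field is non-negative, or those where it changes sign. We prove that the quenched probability to survive until time $n$ is almost surely $\exp(-n^{\theta+o(1)})$, where
\[
\theta=\frac{\zeta}{1+\zeta},\qquad \zeta=\inf_{0<g<2}\frac{4+g^2}{2d_g},
\]
and $d_g$ is the fractal dimension of Liouville quantum gravity with parameter $g$. In particular $0.433<\theta\le 5/11$. The surviving walk is superdiffusive and localized: it ends at distance $n^{1-\theta+o(1)}$ from the origin, in one of $n^{o(1)}$ islands of diameter $n^{(1-\theta)/2+o(1)}$. We obtain the exponents for a two-parameter family of environments, which includes the thick points of the field and log-Gaussian Cox traps. The main step is to show that travelling a distance $R$ costs $R^{\zeta+o(1)}$. It relies on a renormalization scheme governed by a Hamilton--Jacobi equation, whose Hamiltonian is the distance exponent of Liouville first passage percolation.
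\end{abstract}

\maketitle

{\it Conventions.} We write $\N=\{1,2,\ldots\}$. On $\R^2$, $|\cdot|$ is the supremum norm, which we use for all distances, and $\|\cdot\|$ is the Euclidean norm. The set $B(z,r)=\{w\in\R^2\colon |w-z|\le r\}$ is the square of radius $r$ centered at $z$. The symbols $c$ and $C$ stand for positive constants that depend only on the parameters of the model and need not be the same at each occurrence.

\section{Introduction and model}
\label{sec:intro}

We study a planar simple random walk moving through a frozen set of soft traps. The traps are read off a Gaussian free field, so they are strongly correlated and leave holes of polynomial size. Our main results, Theorems~\ref{thm:surv} and~\ref{thm:loc}, give the exponent in the stretched exponential decay of the quenched survival probability and describe where the surviving walk is to be found. They rest on Theorem~\ref{thm:cross}, which determines the exponent of the cost of crossing the traps. For the sign set of the field this cost is sublinear in the distance, and its exponent is expressed through the dimensions of Liouville quantum gravity (LQG).

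Our starting point is the work of Poisat and Simenhaus~\cite{PS20} on $\Z$. There the traps form a renewal process whose gaps have a power-law tail with exponent $a>0$. They prove that the logarithm of the survival probability, divided by $n^{a/(a+2)}$, converges in law. In~\cite{PS24} they show that the walk localizes in one gap. The basic example of such a renewal process is the zero set of a random walk, which plays the role of the free field in dimension one. It corresponds to $a=1/2$ and to the exponent $1/5$. The present paper treats the planar counterpart of this example, at the level of exponents. The new difficulty is that the walk may now go around the traps, and use holes of all sizes as corridors.

\medskip
{\it Outline.} The model is defined in the rest of Section~\ref{sec:intro}, where we also review related work. Section~\ref{sec:results} introduces the exponents, states the theorems and ends with comments and open questions. Section~\ref{sec:tools} collects our tools. The estimates on the environment behind the lower and upper bounds on the survival probability are proved in Sections~\ref{sec:LB} and~\ref{sec:UB}, and assembled in Section~\ref{sec:proof}. A Gaussian computation is left to the appendix.

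\subsection{A random walk in $\Z^2$ among soft traps}

Let $S=(S_n)_{n\ge0}$ be the simple random walk on $\Z^2$, with law $\bP_x$ when $S_0=x$, and put $\bP=\bP_0$. Fix $\beta\in(0,\infty)$ and a set of traps $\tau\subset\Z^2$. Every visit to $\tau$ at a positive time is fatal with probability $1-e^{-\beta}$, independently of the others. The death time $\sigma$ thus satisfies
\begin{equation}
\bP_x(\sigma>n\mid S)=\exp\Big(-\beta\sum_{i=1}^n\ind_{\{S_i\in\tau\}}\Big).
\end{equation}
We are interested in the following functions of $\tau$:
\begin{equation}
Z_n=\bP(\sigma>n),\qquad F_n=-\log Z_n .
\end{equation}
The graph $(i,S_i)_{i\le n}$ can be viewed as a $(1+2)$-directed polymer repelled by the columns $\N\times\tau$. Then $Z_n$ is its partition function and $\bP(\,\cdot\mid\sigma>n)$ is the polymer measure.

\subsection{Assumption on the traps}

We write $\bbP$ for the law of the environment. Let $h$ be the discrete Gaussian free field on $\Z^2$ pinned at the origin. This is the centered Gaussian field with $h(0)=0$ and, for $x\ne x'$,
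\begin{equation}
\label{eq:gff}
\bbE\big[(h(x)-h(x'))^2\big]=\frac1{2\pi}\int_{[-\pi,\pi]^2}\frac{|1-e^{iu\cdot(x-x')}|^2}{4-2\cos u_1-2\cos u_2}\,\dd u=2\log|x-x'|+O(1).
\end{equation}
Let $(\eta_x)_{x\in\Z^2}$ be i.i.d.\ real random variables, independent of $h$, such that
\begin{equation}
\label{eq:tail}
\lim_{u\to\infty}-\frac1u\log\bbP(\eta_0>u)=\gamma\in(0,\infty].
\end{equation}
The choice $\eta\equiv0$ is allowed and gives $\gamma=\infty$. We set
\begin{equation}
Q_g=\frac2g+\frac g2,\qquad \gamma_*=\gamma\wedge2,\qquad q=Q_{\gamma_*}\ge2 .
\end{equation}
Fix $\alpha\in(-2,q)$, put $\bq=q-\alpha>0$, and define
\begin{equation}
\tau^+=\{x\in\Z^2\colon h(x)+\eta_x\ge\alpha\log(1+|x|)\}.
\end{equation}
Throughout the paper we are in one of two cases:
\begin{itemize}
\item[(A)] $\tau=\tau^+$;
\item[(B)] $\gamma\ge2$, $\alpha\ge0$, and $\tau$ is the set of sites of $\tau^+$ with a nearest neighbor outside $\tau^+$.
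\end{itemize}
The main example is $\eta\equiv0$ and $\alpha=0$. Then (A) is the {\it sign set} $\{h\ge0\}$ and (B) is the {\it nodal set} of $h$. For $\eta\equiv0$ and $\alpha>0$, the traps in (A) are the $\alpha$-thick points. If $\eta_0$ is exponential with parameter $\gamma$ and $\alpha=0$, then (A) is a Cox environment: given $h$, the sites are traps independently, with probabilities $1\wedge e^{\gamma h(x)}$.

\subsection{Parabolic Anderson model with a log-correlated potential}

The function $\bP(S_n=x,\sigma>n)$ solves a discrete-time heat equation with potential $-\beta\ind_\tau$. We are thus dealing with a parabolic Anderson model, for which we refer to König~\cite{Ko16}. Correlated potentials are among the directions proposed in Section~7.2 of that book.

For independent traps in the plane, $F_n$ is asymptotic to a multiple of $n/\log n$, see Sznitman~\cite{Sz98} and Antal~\cite{An95}. Sznitman proved, in the Brownian setting, that the particle is pinned in $n^{o(1)}$ islands. For hard Bernoulli traps, Ding and Xu~\cite{DX19,DX20} reduced this to a single ball, and the law of the walk in that ball was found in~\cite{DFSX}. Fukushima~\cite{Fu09} derives quenched asymptotics from Lifshitz tails and applies this to traps on a perturbed lattice. Lacoin~\cite{La12} studies the fluctuations of crossing paths in a potential with power-law correlations. In these models the cost of crossing grows linearly with the distance. We know of no earlier result on survival among log-correlated traps. The works on the free field that are closest to ours are discussed in Comment~5 below.

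\section{Results}
\label{sec:results}

Two exponents enter our main theorems. The first one measures the cost of travelling (Section~\ref{sec:cross}) and the second one the size of the holes (Section~\ref{sec:holes}). They are combined in Section~\ref{sec:statement}.

\subsection{Asymptotic cost of crossing traps}
\label{sec:cross}

For $r\in\N$ and $x\in\Z^2$, define
\begin{equation}
H_r=\inf\{n\ge0\colon|S_n-S_0|\ge r\},\qquad \lambda(x,r)=-\log\bP_x(\sigma>H_r).
\end{equation}
We will compare $\lambda$ with a geometric quantity. Let
\begin{equation}
\delta(z)=1+\dist(z,\tau),\qquad z\in\R^2 .
\end{equation}
If $\Gamma$ is a finite union of segments, $\cost(\Gamma)$ denotes the integral of $1/\delta$ over $\Gamma$ with respect to Euclidean length. Let $D(z,z')$ be the infimum of the costs of the polygonal paths from $z$ to $z'$. This is the quasi-hyperbolic metric~\cite{GeP76} of the complement of $\tau$, cut off at the lattice scale.

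Let $\mathbf h$ be a continuum whole-plane Gaussian free field with average zero on the unit circle, and let $\mathbf h_a(z)$ be its average on the circle of radius $a$ around $z$. In Liouville first passage percolation (LFPP) with parameter $\xi$ at scale $a$, the length of a piecewise $C^1$ path is the integral of $e^{\xi\mathbf h_a}$ along it. For $g\in(0,2)$, let $d_g$ be the fractal dimension of $g$-LQG~\cite{DZZ19,DG20}, and put $\xi_g=g/d_g$. Our proofs use only the following facts about it.

\begin{proposition}[Ding and Gwynne {\cite[Theorems 1.2 and 1.5, Proposition 1.7]{DG20}}]
\label{pr:DG}
The maps $g\mapsto d_g$ and $g\mapsto\xi_g$ are continuous and increasing, and $g\mapsto\xi_gQ_g-\xi_g^2/2$ is non-increasing. One has $d_{0+}=2$ and $d_{\sqrt{8/3}}=4$, and $d_2:=d_{2-}$ lies in $(4.77,4.9)$.

Let $U$ be a bounded convex open set and $E\subset U$ a closed segment or square. Consider LFPP with parameter $\xi_g$ at scale $1/T$. With probability tending to one as $T\to\infty$, both the diameter of $E$ for paths constrained to $\overline U$ and the distance from $E$ to $\partial U$ are equal to $T^{\xi_gQ_g-1+o(1)}$.
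\end{proposition}

We set $\xi_*=\gamma_*/d_{\gamma_*}\le1$ and define the {\it crossing exponent}
\begin{equation}
\label{eq:zeta}
\zeta=\inf_{0<g<\gamma_*}\xi_g(Q_g-\alpha)=\inf_{0<g<\gamma_*}\frac{4+g^2-2\alpha g}{2d_g}.
\end{equation}
Since $Q_g\ge q$ and $\xi_gQ_g\ge2/5$ in this range, $\zeta$ is positive. Letting $g$ tend to either endpoint gives
\begin{equation}
\label{eq:zetabounds}
0<\zeta\le\min\{1,\xi_*\bq\}.
\end{equation}

\begin{theorem}
\label{thm:cross}
Almost surely,
\[
\lim_{R\to\infty}\frac{\log\lambda(0,R)}{\log R}=\lim_{|z|\to\infty}\frac{\log D(0,z)}{\log|z|}=\zeta .
\]
\end{theorem}

\subsection{The largest holes}
\label{sec:holes}

The {\it hole exponent} is
\begin{equation}
\rho=\frac{2+\alpha}{2+q}\in(0,1).
\end{equation}

\begin{proposition}
\label{pr:holes}
Almost surely, $\max_{B(0,R)}\delta=R^{\rho+o(1)}$ as $R\to\infty$. Moreover, for all $s\in(0,\rho/2)$, the set $\{z\in B(0,R)\colon\delta(z)>R^{\rho-s}\}$ can be covered by $R^{2(2+q)s+o(1)}$ squares of radius $R^{\rho-s}$.
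\end{proposition}

When $\eta\equiv0$, the value of $\rho$ is due to Daviaud~\cite{Da06}, who found the size of the largest square on which the field in a box is uniformly high.

\subsection{Statement of the results}
\label{sec:statement}

The energy--entropy argument of~\cite{PS20} now suggests the answer. Reaching the best hole within distance $R$ costs about $R^\zeta$, and staying there for a time $n$ costs about $nR^{-2\rho}$. The two terms balance when $R=n^\nu$, and they are then equal to $n^\theta$, where
\begin{equation}
\label{eq:exponents}
\nu=\frac1{\zeta+2\rho},\qquad\theta=\zeta\nu=1-2\rho\nu .
\end{equation}

\begin{theorem}
\label{thm:surv}
For every $\beta>0$, almost surely,
\[
Z_n=\exp\big(-n^{\theta+o(1)}\big),\qquad n\to\infty .
\]
\end{theorem}

\begin{theorem}
\label{thm:loc}
The following holds almost surely. For every $\gep>0$ and all large $n$, there is a set $\cU_n\subset\{z\colon n^{\nu-\gep}\le|z|\le n^{\nu+\gep}\}$, which depends on $\tau$ and is a union of at most $n^\gep$ squares of radius $n^{\rho\nu}$, such that
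\begin{equation}
\label{eq:loc}
\lim_{n\to\infty}\bP\Big(S_n\in\cU_n,\ \max_{i\le n}|S_i|\le n^{\nu+\gep}\ \Big|\ \sigma>n\Big)=1 .
\end{equation}
The size of these islands is optimal, in the sense that
\begin{equation}
\label{eq:fav}
\max_{x\in\Z^2}\bP(S_n=x\mid\sigma>n)=n^{-2\rho\nu+o(1)} .
\end{equation}
\end{theorem}

Most of the work goes into Theorem~\ref{thm:cross}. Let us describe the idea when $\alpha=0$. Fix a large scale $N$. Suppose that crossing a square of radius $N^t$, on which the field averages $y\log N$, costs $N^{u(t,y)}$. When $t$ increases slightly, the field varies little on the scale $\log N$, so $u$ may be linearized in $y$. The optimization over paths then becomes LFPP with parameter $|\partial_yu|$. This leads to the Hamilton--Jacobi equation
\begin{equation}
\label{eq:HJ}
\partial_tu=\mathcal H(|\partial_yu|),\qquad\text{where }\mathcal H(\xi_g)=\xi_gQ_g .
\end{equation}
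The boundary condition is $u=0$ at the lattice scale $t=0$ and on the line $y=-qt$, below which the squares contain no trap. We do not need to solve~\eqref{eq:HJ}. We prove two one-step inequalities that hold at all places and scales simultaneously (Lemma~\ref{lem:step}). We iterate them along an explicit supersolution in Section~\ref{sec:LB} and an explicit subsolution in Section~\ref{sec:UB}. Both have a value arbitrarily close to $\zeta$ at $(t,y)=(1,0)$.

\subsection{Comments}
\mbox{}

\smallskip
{\noindent\bf 1.} For the sign set and the nodal set, $\rho=1/2$, so that $\theta=\zeta/(1+\zeta)$ and $\nu=1-\theta$. The choice $g=\sqrt{8/3}$ gives $\zeta\le5/6$. The bounds of Gwynne and Pfeffer~\cite[Theorem 2.3]{GP19} give $\xi_gQ_g\ge3-\sqrt5$ for all $g\in(0,2)$; see~\cite{CP26} for recent improvements of their bounds. Hence
\[
0.433<\theta\le\tfrac5{11},\qquad\tfrac6{11}\le\nu<0.567 .
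\]

\smallskip
{\noindent\bf 2.} If $\alpha\ge\xi_*$, the infimum in~\eqref{eq:zeta} is reached as $g\to\gamma_*$. Indeed, $\xi_g(Q_g-\alpha)$ is then the sum of the non-increasing functions $\xi_gQ_g-\xi_g^2/2$ and $\xi_g^2/2-\alpha\xi_g$. For traps on the $\alpha$-thick points with $0.42\le\alpha<2$, the answer therefore involves only the dimension of {\it critical} LQG:
\[
\zeta=\frac{2(2-\alpha)}{d_2},\qquad\theta=\frac{4(2-\alpha)}{4(2-\alpha)+(2+\alpha)d_2}.
\]
For $\gamma=\sqrt{8/3}$ and $\alpha\ge1/\sqrt6$ all the exponents are explicit, with $\zeta=5/6-\alpha/\sqrt6$. If $g\mapsto\xi_gQ_g$ is non-increasing, which we cannot prove, then $\zeta=4/d_2$ for the sign set.

\smallskip
{\noindent\bf 3.} The exponents do not depend on $\beta$, and they depend on the law of $\eta_0$ only through $\gamma\wedge2$. In particular they freeze at $\gamma=2$. There is also a transition in $\alpha$. The bound $\xi_gQ_g\ge1-\sqrt2\,\xi_g$ from~\cite{GP19} gives $\zeta=1$ for $\alpha\le-\sqrt2$. On the other hand, $\zeta<1$ when $\alpha>-1/\sqrt6$ and $\gamma\ge\sqrt{8/3}$.

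\smallskip
{\noindent\bf 4.} The surviving walk is always superdiffusive. By~\eqref{eq:zetabounds} and $2-2\rho=2\bq/(2+q)$, we have $\nu>1/2$ as soon as $d_g>(2+g)^2/4$ at $g=\gamma_*$. This follows from $d_g>2$ if $g\le0.82$, from the bound $d_g\ge\sqrt6\,g$ of~\cite[Theorem 1.2]{DG20} if $0.82\le g\le\sqrt{8/3}$, and from $d_g>4$ otherwise. By contrast, the walk of~\cite{PS20,PS24} with $a=1/2$ travels a distance of order $n^{2/5}$.

\smallskip
{\noindent\bf 5.} The result closest to Theorem~\ref{thm:cross} is that of Ding, Zeitouni and Zhang~\cite{DZZ19}, who express the off-diagonal decay of the Liouville heat kernel through $d_g$. Heuristically, our maximal holes are squares of unit LQG size, as in the subdivision model of~\cite{GHPR}. However, the cost of a lattice step is bounded, however high the field is. The cost of a path therefore does not scale when a constant is added to the field, and this is why all the parameters $g<\gamma_*$ appear in~\eqref{eq:zeta}. We borrow from~\cite{DD19,DZZ19,DG20} the use of a white noise decomposition together with a percolation argument. Comparing a monotone scheme with smooth sub- and supersolutions is in the spirit of Barles and Souganidis~\cite{BS91}.

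\smallskip
{\noindent\bf 6.} Our results are less precise than the one-dimensional ones: we obtain neither a limit law for $F_n$ nor localization in a single island. We expect that, after a random normalization, $F_n$ converges to a variational formula like that of~\cite{PS20}, with the linear term replaced by an LQG distance and the Poisson process by a Cox process. Hard traps are not covered either.

\section{Key tools}
\label{sec:tools}

After some notation, we give in Section~\ref{sec:conf} random walk estimates that hold for any set of traps. Section~\ref{sec:field} splits the field into bands of scales. Section~\ref{sec:tech} contains a gluing lemma and the properties of a single band. Good environments are defined in Section~\ref{sec:good}, where we also derive the one-step inequalities.

\subsection{Notations}

Two sites of $r\Z^2$ are $*$-neighbors if their distance is $r$, which includes diagonal neighbors. A compact set $\Gamma\subset\R^2$ {\it surrounds} a set $E$ if $E$ does not meet the unbounded component of $\R^2\setminus\Gamma$. An {\it $r$-ring at $z$} is a connected finite union of segments that is contained in $B(z,r)$ and surrounds $B(z,r/2)$.

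To treat the two cases together, we set
\[
\begin{array}{llll}
\text{in case (A):}&\langle y\rangle=\max\{-y,0\}&\text{and}&\cP=[0,\xi_*],\\[2pt]
\text{in case (B):}&\langle y\rangle=|y|&\text{and}&\cP=[-\xi_*,\xi_*].
\end{array}
\]

\subsection{Confinement estimates}
\label{sec:conf}

In this subsection $\tau$ is an arbitrary non-empty subset of $\Z^2$, and the constants depend only on $\beta$.

\begin{lemma}
\label{lem:kill}
If $r\ge8$ and $B(x,\frac78r)$ contains a trap, then $\bP_x(\sigma\le H_r)\ge c/\log r$. In particular $\lambda(x,r)\ge c/\log r$.
\end{lemma}

\begin{proof}
Let $x'$ be such a trap. If $x'=x$, the walk is there at time $2$ with probability $1/4$. Otherwise it visits $x'$ before $H_r$ with probability $G(x,x')/G(x',x')$, where $G$ is the Green function of the square. The standard bounds $G(x,x')\ge c$ and $G(x',x')\le C\log r$, see~\cite[Chapter 6]{LL10}, give the result.
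\end{proof}

Let $U_r=\{x\in\Z^2\colon\delta(x)>r\}$. Outside this set, both waiting and moving are costly.

\begin{lemma}
\label{lem:forest}
There is $c_1>0$ such that, for all $x\in\Z^2$ and all integers $r\ge4$ and $n,l\ge0$,
\[
\bP_x\big(\sigma>n,\ S_0,\ldots,S_n\notin U_r,\ |S_n-x|\ge2rl\big)\le C\log r\,\exp\Big(-\frac{c_1}{\log r}\Big(\frac n{r^2}+l\Big)\Big).
\]
\end{lemma}

\begin{proof}
Put $\mu=c_1/(r^2\log r)$. The variable $H_{2r}/r^2$ has an exponential tail, uniformly in $r$. So $\bE[e^{\mu H_{2r}}]\le1+Cc_1/\log r\le2$ if $c_1$ is small. For $x'\notin U_r$, Lemma~\ref{lem:kill} gives, after decreasing $c_1$,
\[
\bE_{x'}\big[e^{\mu H_{2r}};\sigma>H_{2r}\big]\le\bE\big[e^{\mu H_{2r}}\big]-\bP_{x'}(\sigma\le H_{2r})\le e^{-c_1/\log r}.
\]
Let $H^{(0)}=0$, and let $H^{(i+1)}$ be the first time after $H^{(i)}$ at which the walk is at distance $2r$ from $S_{H^{(i)}}$. On the event in the statement, $H^{(i)}\le n<H^{(i+1)}$ for some $i\ge l$, and then $1\le e^{\mu(H^{(i+1)}-n)}$. By the Markov property, a given $i$ contributes at most $2e^{-\mu n}e^{-c_1i/\log r}$. It remains to sum over $i\ge l$.
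\end{proof}

\begin{lemma}
\label{lem:strategy}
For all $z\in\R^2$, the walk started at $0$ enters $B(z,1\vee\frac{\delta(z)}{10})$ alive with probability at least $e^{-C(1+D(0,z))}$. Moreover, for all $n$,
\begin{equation}
\label{eq:strategy}
F_n\le C\Big(1+D(0,z)+\frac n{\delta(z)^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take a simple polygonal path from $z_0=0$ to $z$ with cost at most $D(0,z)+1$. Let $z_{i+1}$ be its first point after $z_i$ at distance $\delta(z_i)/10$ from $z_i$, or the endpoint $z$ if there is none. As $\delta$ is $1$-Lipschitz, each piece but the last costs at least $1/11$. So there are at most $11D(0,z)+12$ pieces.

Let $B_i=B(z_i,1\vee\frac{\delta(z_i)}{10})$. From any site of $B_i$, the walk enters $B_{i+1}$ alive with probability at least $c$. Indeed, if $\delta(z_i)$ exceeds a large constant, the invariance principle shows that with probability at least $c$ it enters $B_{i+1}$ before leaving $B(z_i,\delta(z_i)/2)$, which contains no trap. Otherwise it is enough to prescribe a bounded number of steps. This proves the first claim.

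For a site $x$ of the last square, $\bP_x(\sigma>n)\ge e^{-Cn/\delta(z)^2}$. For large $\delta(z)$ this is the usual lower bound on the probability to stay in $B(x,\delta(z)/4)$, and otherwise it follows from $\bP_x(\sigma>n)\ge e^{-\beta n}$. The Markov property gives~\eqref{eq:strategy}.
\end{proof}

\begin{lemma}
\label{lem:spectral}
For $n\ge2$ and $0\le i\le n$,
\begin{equation}
\label{eq:spectral}
Z_i\le Cn\,Z_n\,e^{(n-i)F_n/n}\qquad\text{and}\qquad\max_x\bP(S_n=x\mid\sigma>n)\le C\,\frac{F_n+\log n}n .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_i(x)=\bP(S_i=x,\sigma>i)$ and $V=\beta\ind_\tau$. If $\mathsf P$ is the transition matrix of $S$, the operator $\mathsf A=e^{-V/2}\mathsf Pe^{-V/2}$ is self-adjoint on $\ell^2(\Z^2)$, and $u_i(x)=e^{(V(0)-V(x))/2}\mathsf A^i(0,x)$. By the spectral theorem and Jensen's inequality, $\|\mathsf A^i\ind_0\|_2\le\|\mathsf A^n\ind_0\|_2^{i/n}$. Thus
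\begin{equation}
\label{eq:logconvex}
\|u_i\|_2\le e^\beta\|u_n\|_2^{i/n}.
\end{equation}
Since $\|u_i\|_2\le Z_i\le(2i+1)\|u_i\|_2$, the first bound follows.

Next, let $F'=F_n+\log(2n+1)$, so that $\|u_n\|_2\ge e^{-F'}$ and $1\le F'\le Cn$. Put $s=\lceil n/F'\rceil$. By~\eqref{eq:logconvex}, $\|u_{n-s}\|_2\le C\|u_n\|_2$. The Cauchy--Schwarz inequality and $\mathsf P^{2s}(0,0)\le C/s$ then give
\[
\|u_n\|_\infty^2\le\frac Cs\|u_{n-s}\|_2^2\le\frac Cs\|u_n\|_2^2\le\frac Cs\|u_n\|_\infty Z_n .
\]
This is the second bound.
\end{proof}

\subsection{A decomposition of the field}
\label{sec:field}

Let $W$ be a white noise on $\R^2\times(0,\infty)$, independent of $\eta$. Fix a smooth radial function $\omega\ge0$, supported in the unit disk, with $\int\omega^2=1$. Put $\omega_t(z)=t^{-3/2}\omega(z/t)$ and, for $0<a\le b$,
\begin{equation}
\Phi_{a,b}(z)=\int_a^b\!\!\int_{\R^2}\omega_t(z-w)\,W(\dd w,\dd t).
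\end{equation}
This is a smooth stationary Gaussian field with variance $\log(b/a)$. Its value at $z$ depends only on the noise above $B(z,b)$, and $\Phi_{ra,rb}(r\,\cdot)$ has the same law as $\Phi_{a,b}$. Moreover,
\begin{equation}
\label{eq:incr}
\bbE\big[(\Phi_{a,b}(z)-\Phi_{a,b}(z'))^2\big]\le C\int_a^\infty\Big(1\wedge\frac{|z-z'|^2}{t^2}\Big)\frac{\dd t}t\le C\,\frac{|z-z'|^2}{a^2}.
\end{equation}

We will use a standard consequence of the inequalities of Dudley and Borell--TIS~\cite{AT07}. Let $X$ be a continuous centered Gaussian field on a square of radius $a$, with variance at most $v$ and $\bbE[(X(z)-X(z'))^2]\le C|z-z'|/a$. Then, for some $C'$ depending only on $C$,
\begin{equation}
\label{eq:borell}
\bbP(\sup|X|\ge C'+u)\le2e^{-u^2/(2v)},\qquad u\ge0 .
\end{equation}

The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}
\label{pr:coupling}
{\rm(1)} The field $h$ can be built from $W$ in such a way that, for all $T\ge1$ and $x\in\Z^2$, the variable $h(x)-\Phi_{1,T}(x)+\Phi_{1,T}(0)$ is centered Gaussian with variance at most $C\log(2+|x|/T)$.

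{\rm(2)} The fields $\mathbf h_{1/T}$ and $\Phi_{1,T}(T\,\cdot)$ can be coupled so that, with probability tending to one as $T\to\infty$, they differ by at most $(\log T)^{3/4}$ on $B(0,2)$.
\end{proposition}

From now on $h$ is the field given by (1).

\subsection{Two technical lemmas}
\label{sec:tech}

\begin{lemma}
\label{lem:glue}
Let $\cV\subset r\Z^2$ be finite and $*$-connected, and for each $w\in\cV$ let $\Gamma_w$ be an $r$-ring at $w$. Then $\bigcup_w\Gamma_w$ is connected, and it surrounds every set that $\bigcup_wB(w,r/2)$ surrounds.
\end{lemma}

\begin{proof}
The unbounded component of the complement of $\bigcup_w\Gamma_w$ avoids every $B(w,r/2)$, which gives the second claim.

For the first one, let $w,w'$ be $*$-neighbors and suppose that $\Gamma_w$ and $\Gamma_{w'}$ are disjoint. Let $O$ and $O'$ be the unbounded components of their complements. As $B(w',r/2)\not\subset B(w,r)$, the ring $\Gamma_{w'}$ is not contained in $B(w,r)$. It thus meets $O$, and by connectedness $\Gamma_{w'}\subset O$. Likewise $\Gamma_w\subset O'$. Take $x\in B(w,r/2)\cap B(w',r/2)$, which lies in neither $O$ nor $O'$. Follow a half-line from $x$ until it first meets one of the rings, say $\Gamma_w$. This segment avoids $\Gamma_{w'}$ and ends in $O'$. Hence $x\in O'$, a contradiction.
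\end{proof}

\begin{lemma}
\label{lem:band}
Fix $\kappa>0$ and $g_0\in(0,2)$, and let $\phi=\Phi_{1,T}$. With probability tending to one as $T\to\infty$, the following properties hold.
\begin{itemize}
\item[(i)] $|\phi|\le3\log T$ on $B(0,2T)$, and $\min_{B(0,T/2)}\phi\le-(2-\kappa)\log T$.
\item[(ii)] The quantity $\phi(x)+\eta_x$ is at most $(q+\kappa)\log T$ at all sites of $B(0,2T)$. It is at least $(q-\kappa)\log T$ at some site of $B(0,T/2)$, and at most $-(2-\kappa)\log T$ at some site of $B(0,T/2)$.
\item[(iii)] Let $z_0,\ldots,z_I$ be any points with $|z_0|\le T/2+1$ and $|z_I|\ge T$, such that $|z_i|<T$ and $|z_{i+1}-z_i|\le1$ for $i<I$. Then
\[
\sum_{i<I}e^{p\phi(z_i)}\ge T^{\zeta+\alpha p-\kappa}\qquad\text{for all }p\in\cP .
\]
\item[(iv)] There is a $*$-connected set $\cV\subset\Z^2\cap B(0,T-1)$ such that $\bigcup_{w\in\cV}B(w,1/2)$ surrounds $B(0,T/2)$ and
\[
\sum_{w\in\cV}e^{\xi_{g_0}\phi(w)}\le T^{\xi_{g_0}Q_{g_0}+\kappa}.
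\]
\end{itemize}
\end{lemma}

\begin{proof}
All the statements in this proof hold with probability tending to one. By~\eqref{eq:incr}, \eqref{eq:borell} and a union bound,
\begin{equation}
\label{eq:osc}
|\phi(z)-\phi(z')|\le(\log T)^{3/4}\qquad\text{whenever }z\in B(0,2T)\text{ and }|z-z'|\le2 .
\end{equation}

{\it Upper bounds in (i) and (ii).} The bound on $|\phi|$ follows from~\eqref{eq:osc} and a union bound over the sites. For $0<g<\gamma_*$ we have $\bbE[e^{g\eta_0}]<\infty$. So the maximum of $\phi+\eta$ over the sites of $B(0,2T)$ exceeds $u\log T$ with probability $O(T^{2+g^2/2-gu})$. This tends to zero if $u>Q_g$, and we take $g$ close to $\gamma_*$.

{\it High and low sites.} Let $g\in(0,2)$ and $s>0$. By scaling and Kahane's theorem on subcritical multiplicative chaos~\cite{Ka85,RV14}, the variable
\[
T^{-2-g^2/2}\int_{B(0,T/4)}e^{g\phi(z)}\,\dd z
\]
converges in law to an almost surely positive limit. The points where $|\phi-g\log T|>s\log T$ contribute at most $T^{-s^2/2}$ to its expectation, by Gaussian tilting. Hence the other points cover an area of at least $T^{2-g^2/2-3s}$. By~\eqref{eq:osc}, at least that many sites of $B(0,T/2)$ satisfy $\phi\ge(g-2s)\log T$.

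We now condition on $\phi$. If $\gamma<2$, take $g=\gamma$ and $s$ small. By~\eqref{eq:tail}, the maximum of $\eta$ over these sites is at least $\gamma^{-1}(2-\gamma^2/2-4s)\log T$. As $\gamma+\gamma^{-1}(2-\gamma^2/2)=q$, this gives the high site in (ii). If $\gamma\ge2$, take $g$ close to $2$, and note that the value of $\eta$ at the first of these sites is tight. The latter argument, applied to $-\phi$, gives the low sites in (i) and (ii) for every $\gamma$.

{\it Proof of (iii).} First fix $p\in\cP$ with $0<|p|<\xi_*$, and write $|p|=\xi_g$ with $g<\gamma_*$. We use Proposition~\ref{pr:coupling}(2), Proposition~\ref{pr:DG} with $E=B(0,2/3)$ and $U$ the interior of $B(0,1)$, and the symmetry of $\phi$. They show that the integral of $e^{p\phi}$ along any path from $B(0,2T/3)$ to $\partial B(0,T)$ is at least $T^{\xi_gQ_g-o(1)}$. Apply this to the polygon through $z_0,\ldots,z_I$. With~\eqref{eq:osc}, we find that the sum in (iii) is at least $T^{\xi_gQ_g-\kappa/2}$. Moreover
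\[
\xi_gQ_g\ge\zeta+\alpha|p|\ge\zeta+\alpha p,
\]
because $p<0$ occurs only in case (B), where $\alpha\ge0$. Finally, by (i), changing $p$ by $s$ changes the ratio of the two sides in (iii) by a factor of at most $T^{(3+|\alpha|)|s|}$. So finitely many values of $p$ suffice.

{\it Proof of (iv).} Apply Proposition~\ref{pr:DG} to each side $E$ of the square $B(0,3/4)$, with $U$ the open $1/8$-neighborhood of $E$, and concatenate the four paths joining the corners. After scaling, we get a closed curve in $\{5T/8\le|z|\le7T/8\}$ that winds once around $B(0,T/2)$. The integral of $e^{\xi_{g_0}\phi}$ along it is at most $T^{\xi_{g_0}Q_{g_0}+o(1)}$. Let $\cV$ be the set of sites $w$ such that $B(w,1/2)$ meets the curve. For $w\in\cV$, the square $B(w,2)$ contains a part of the curve of length at least $1$. Each point lies in at most $25$ such squares. So~\eqref{eq:osc} gives the bound on the sum.
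\end{proof}

\subsection{Good environments}
\label{sec:good}

\subsubsection{Additional notations}
Fix $\gep\in(0,1)$. Choose $g_0\in(0,\gamma_*)$ such that $\xi_0:=\xi_{g_0}$ and $\zeta_0:=\xi_0(Q_{g_0}-\alpha)$ satisfy
\begin{equation}
\label{eq:zeta0}
\xi_0\bq\le\zeta_0\le\zeta+\gep .
\end{equation}
The first inequality is automatic, since $Q_{g_0}\ge q$. Put $A=5+|\alpha|+\bq$ and fix an integer $m$ with
\begin{equation}
\label{eq:m}
m\ge A^2/\gep^2,\qquad 8/m\le\min\{\rho,\,1-\rho,\,\bq\rho\}.
\end{equation}
The large parameter is an integer $j$. Let $M$ be the power of two in $[j^2,2j^2)$, and set
\[
K=2^j,\quad N=K^m,\quad L=\log N,\quad t_k=\frac km,\quad r_k=K^k=N^{t_k},\quad b_k=\frac{r_k}M .
\]
The words ``$j$ large'' and the symbols $o(\cdot)$ refer to $j\to\infty$ with all the other parameters fixed. We work in the nested annuli
\[
\bbA_k=\{z\colon(k+1)N\le|z|\le(L-k)N\},\qquad\bbA=\bbA_{m+3}.
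\]
If $z\in\bbA_k$ then $B(z,N)\subset\bbA_{k-1}$. On $\bbA_0$ we have $\log(1+|z|)=L+o(L)$.

For $0\le k\le m$, let $\cR_k(z)$ be the infimum of the costs of the $r_k$-rings at $z$. The {\it height} of $z$ at level $k$ is
\begin{equation}
y_k(z)=\frac{\Phi_{r_k,N}(z)}L-\alpha(1-t_k).
\end{equation}
Note that $y_m=0$. A {\it child} of $z$ at level $k\ge1$ is a point $w\in B(z,r_k)$ such that
\begin{equation}
\label{eq:child}
|y_{k-1}(w)-y_k(z)|\le\frac{4+|\alpha|}m .
\end{equation}

\subsubsection{Definition}
Let $1\le k\le m$. A site $v\in b_k\Z^2$ is {\it $k$-good} if:
\begin{itemize}
\item for each $0\le i<k$, the field $\Phi_{r_i,b_k}(v+r_i\,\cdot)$ satisfies (i) of Lemma~\ref{lem:band} with $T=b_k/r_i$ and $\kappa=1/(2m)$;
\item the pair $(\Phi_{1,b_k}(v+\cdot),\eta_{v+\cdot})$ satisfies (ii) with $T=b_k$ and $\kappa=1/(2m)$;
\item the field $\Phi_{r_{k-1},b_k}(v+r_{k-1}\,\cdot)$ satisfies (iii) and (iv) with $T=K/M$ and $\kappa=\gep$.
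\end{itemize}
The set $\Omega_j$ of good environments is the intersection of the following three events.
\begin{itemize}
\item[$\Omega_j^{(1)}$:] For all sites $x$ and all points $z,z'$ of $B(0,2LN)$,
\begin{align*}
|h(x)-\Phi_{1,N}(x)|&\le L^{3/4},\\
|\Phi_{b_k,r_k}(z)|&\le L^{3/4}&&(1\le k\le m),\\
|\Phi_{r_k,N}(z)-\Phi_{r_k,N}(z')|&\le L^{3/4}&&(0\le k\le m,\ |z-z'|\le r_k).
\end{align*}
\item[$\Omega_j^{(2)}$:] For $0\le k\le m$,
\[
\sum_{w\in r_k\Z^2\cap B(0,2LN)}e^{2|\Phi_{r_k,N}(w)|}\le N^{4(1-t_k)+1/m}.
\]
\item[$\Omega_j^{(3)}$:] For $1\le k\le m$ and $z\in\bbA_0$, there is a nearest-neighbor circuit $\cC$ of $k$-good sites of $b_k\Z^2$ whose polygon surrounds $B(z,r_k/2)$, and such that $B(v,2b_k)\subset B(z,\frac78r_k)$ for all $v\in\cC$.
\end{itemize}
Such a circuit has at most $4M^2$ sites.

\subsubsection{One step of the renormalization}

\begin{lemma}
\label{lem:step}
For $j$ large, the following holds on $\Omega_j$ for all $1\le k\le m$ and $z\in\bbA_k$.
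\begin{itemize}
\item[(a)] If $\langle y_k(z)\rangle\le\bq t_k-1/m$, then $B(z,\frac78r_k)$ contains a trap.
\item[(b)] If $y_k(z)\le-\bq t_k-1/m$, then $\cR_k(z)\le K$, and $\delta\ge b_k$ at some point of $B(z,r_k)$.
\item[(c)] Let $z=z_0,z_1,\ldots,z_I$ satisfy $|z_{i+1}-z_i|\le r_{k-1}$ and $|z_I-z|>\frac78r_k$. There is a set $\cI\subset\{0,\ldots,I-1\}$ such that $z_i$ is a child of $z$ for each $i\in\cI$, and
\[
\sum_{i\in\cI}N^{p(y_{k-1}(z_i)-y_k(z))}\ge K^{\zeta-2\gep}\qquad\text{for all }p\in\cP .
\]
\item[(d)] There is a finite set $\cW$ of children of $z$ such that
\[
\cR_k(z)\le\sum_{w\in\cW}\cR_{k-1}(w)\qquad\text{and}\qquad\sum_{w\in\cW}N^{\xi_0(y_{k-1}(w)-y_k(z))}\le K^{\zeta_0+2\gep}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $b=b_k$, $r=r_{k-1}$, $t=t_k$ and $y=y_k(z)$. Let $\cC$ be the circuit given by $\Omega_j^{(3)}$. By $\Omega_j^{(1)}$, uniformly over the sites $x$ and the points $w$ of $B(z,r_k)$,
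\begin{align}
h(x)+\eta_x-\alpha\log(1+|x|)&=\Phi_{1,b}(x)+\eta_x+(y-\alpha t)L+o(L),\label{eq:fine}\\
(y_{k-1}(w)-y)L&=\Phi_{r,b}(w)-\alpha\log K+o(L).\label{eq:onestep}
\end{align}
Recall that $\log b=tL+o(L)$ and $\log K=L/m$.

(a) Take any $v\in\cC$. By (ii), the right-hand side of~\eqref{eq:fine} is at least
\[
\big(y+\bq t-\tfrac1{2m}-o(1)\big)L>0
\]
at some site of $B(v,b/2)$. This site belongs to $\tau^+$, which settles case (A). In case (B) we also have $y\le(2-\alpha)t-1/m$ and $\alpha\ge0$. At another site of the same square, the right-hand side is then at most $(y-\alpha t-2t+\frac1{2m}+o(1))L<0$. A lattice path between the two sites inside the square contains a trap.

(b) For each $v\in\cC$, property (ii) bounds the right-hand side of~\eqref{eq:fine} on $B(v,2b)$ by $(y+\bq t+\frac1{2m}+o(1))L<0$. So these squares contain no trap, and $\delta\ge b$ on the polygon of $\cC$. This polygon is an $r_k$-ring at $z$, with cost at most $4M^2\le K$.

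Before turning to (c) and (d), observe that by (i) and~\eqref{eq:onestep}, every point of $B(v,2b)$ with $v\in\cC$ is a child of $z$.

(c) The polygon through $z_0,\ldots,z_I$ meets the polygon of $\cC$. So $|z_{i_0}-v|\le b/2+r$ for some $i_0<I$ and some $v\in\cC$. As $z_I\notin B(v,2b)$, there is a first index $i_1>i_0$ with $|z_{i_1}-v|\ge b$. Take $\cI=\{i_0,\ldots,i_1-1\}$. By (iii) and~\eqref{eq:onestep}, the sum is at least
\[
K^{-\alpha p-o(1)}(K/M)^{\zeta+\alpha p-\gep}\ge K^{\zeta-2\gep}.
\]

(d) For $v\in\cC$ let $\cV_v$ be the set given by (iv), and put $\cW=\bigcup_{v\in\cC}(v+r\cV_v)\subset r\Z^2$. Choose any $r$-ring at each point of $\cW$. By Lemma~\ref{lem:glue}, the union of those indexed by $v+r\cV_v$ is a $b$-ring at $v$. By the same lemma, the union of these $b$-rings over $v\in\cC$ is an $r_k$-ring at $z$. This gives the first inequality. By (iv) and~\eqref{eq:onestep}, the second sum is at most
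\[
4M^2K^{-\alpha\xi_0+o(1)}(K/M)^{\zeta_0+\alpha\xi_0+\gep}\le K^{\zeta_0+2\gep}.\qedhere
\]
\end{proof}

\section{Lower bound}
\label{sec:LB}

By Lemma~\ref{lem:strategy}, a lower bound on $Z_n$ requires a large hole and a cheap way to reach it. This section provides both.

\begin{proposition}
\label{pr:LB}
For $j$ large, on $\Omega_j$,
\[
\max_{z,z'\in\bbA}D(z,z')\le N^{\zeta+5\gep}\qquad\text{and}\qquad\max_{\bbA_0}\delta\ge N^{\rho-3/m}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1. A supersolution.} Let $\chi(t,y)=(\zeta_0+2\gep)t+\xi_0y$. We prove by induction on $0\le k\le m$ that, for $z\in\bbA_k$,
\begin{equation}
\label{eq:super}
y_k(z)\ge-\bq t_k-\frac Am\quad\Longrightarrow\quad\cR_k(z)\le K^{A+1}N^{\chi(t_k,y_k(z))}.
\end{equation}
By~\eqref{eq:zeta0} and $\xi_0\le1$, the assumption implies $\chi(t_k,y_k(z))\ge-A/m$, so the claimed bound is at least $K$. The boundary of $B(z,1/2)$ shows that $\cR_0(z)\le4$, which settles $k=0$. Lemma~\ref{lem:step}(b) settles the case $k\ge1$ and $y_k(z)\le-\bq t_k-1/m$.

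In the remaining case, \eqref{eq:child} shows that every child $w$ of $z$ satisfies $y_{k-1}(w)\ge-\bq t_{k-1}-A/m$. It also lies in $\bbA_{k-1}$. By Lemma~\ref{lem:step}(d) and the induction hypothesis,
\[
\cR_k(z)\le K^{A+1}N^{\chi(t_k,y_k(z))}\,K^{-\zeta_0-2\gep}\sum_{w\in\cW}N^{\xi_0(y_{k-1}(w)-y_k(z))}\le K^{A+1}N^{\chi(t_k,y_k(z))}.
\]
This proves~\eqref{eq:super}.

\smallskip
{\bf Step 2. All rings are cheap.} By $\Omega_j^{(1)}$ and $\Omega_j^{(2)}$, we have $|\Phi_{r_k,N}|\le(2(1-t_k)+1/m)L$ on $\bbA_0$. As $q\ge2$, this gives $y_k(z)\le\bq(1-t_k)+1/m$. By~\eqref{eq:zeta0},
\[
\chi(t_k,y_k(z))\le(\zeta_0+2\gep)t_k+\zeta_0(1-t_k)+\tfrac1m\le\zeta+3\gep+\tfrac1m .
\]
If the assumption of~\eqref{eq:super} fails, then $\cR_k(z)\le K$ as in Step~1. Since $(A+2)/m\le\gep$, we obtain in all cases
\begin{equation}
\label{eq:rings}
\cR_k(z)\le N^{\zeta+4\gep},\qquad0\le k\le m,\quad z\in\bbA_k .
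\end{equation}

\smallskip
{\bf Step 3. From rings to distances.} For each $k<m$ and $w\in r_k\Z^2\cap\bbA_m$, fix an $r_k$-ring at $w$ with cost at most $2N^{\zeta+4\gep}$. For $z\in\bbA$, let $\Gamma_k(z)$ be the union of these rings over $w\in r_k\Z^2\cap B(z,3r_{k+1})$. There are at most $49K^2$ of them. By Lemma~\ref{lem:glue}, $\Gamma_k(z)$ is connected and surrounds $B(z,2r_{k+1})$. It is contained in $B(z,4r_{k+1})$, and it meets $B(z,2r_k)$.

If $k+1<m$, the connected set $\Gamma_{k+1}(z)$ meets $B(z,2r_{k+1})$ and is not contained in $B(z,4r_{k+1})$. It therefore meets $\Gamma_k(z)$. The point $z$ is joined to $\Gamma_0(z)$ by a segment of cost at most $3$. If $z'\in\bbA$ and $|z-z'|\le N$, then $\Gamma_{m-1}(z)$ and $\Gamma_{m-1}(z')$ have a ring in common. Hence
\[
D(z,z')\le6+196\,mK^2N^{\zeta+4\gep}.
\]
Any two points of $\bbA$ are linked by at most $CL$ such steps. As $2/m<\gep$, the first claim follows.

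\smallskip
{\bf Step 4. A large hole.} Choose $i$ with $\rho-2/m<t_i\le\rho-1/m$, so that $1\le i<m$. By $\Omega_j^{(3)}$, there is an $m$-good site $v$ with $B(v,2b_m)\subset\bbA_m$. By (i) and $\Omega_j^{(1)}$, some $z\in B(v,b_m/2)$ satisfies $\Phi_{r_i,N}(z)\le-(2(1-t_i)-1/m)L$. Then
\[
y_i(z)+\bq t_i\le-(2+\alpha)(1-t_i)+\bq t_i+\tfrac1m=-(2+q)(\rho-t_i)+\tfrac1m\le-\tfrac1m .
\]
Lemma~\ref{lem:step}(b) gives a point of $\bbA_0$ at which $\delta\ge b_i\ge N^{\rho-3/m}$.
\end{proof}

\section{Upper bound}
\label{sec:UB}

We now show that the walk cannot do better than in the previous section. There is no cheaper way to travel, there are no larger holes, and only a few holes are nearly as large.

\begin{proposition}
\label{pr:UB}
For $j$ large, the following holds on $\Omega_j$.
\begin{itemize}
\item[(1)] For every site $x\in\bbA$, $\lambda(x,N)\ge N^{\zeta-5\gep}$.
\item[(2)] If $\rho/4\le t_k\le1$, the set $\{z\in\bbA\colon\delta(z)>2r_k\}$ can be covered by at most $N^{2(2+q)(\rho-t_k)+5/m}$ squares of radius $r_k$. In particular, $\max_{\bbA}\delta\le2N^{\rho+2/m}$.
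\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1. A recursive inequality.} Let $x\in\Z^2$ and $1\le k\le m$. Let $H^{(0)}=0$ and $x_i=S_{H^{(i)}}$, where $H^{(i+1)}$ is the first time after $H^{(i)}$ at which the walk is at distance $r_{k-1}$ from $x_i$. By the Markov property,
\[
\ind_{\{\sigma>H^{(i)}\}}\exp\Big(\sum_{l<i}\lambda(x_l,r_{k-1})\Big),\qquad i\ge0,
\]
is a non-negative martingale with mean one under $\bP_x$. Stop it at the first index $I$ such that $|x_I-x|\ge r_k-r_{k-1}$. This index is almost surely finite, and $H^{(I)}\le H_{r_k}$. By Fatou's lemma, the stopped value has mean at most one. Therefore
\begin{equation}
\label{eq:rec}
\lambda(x,r_k)\ge\inf\sum_{i<I}\lambda(z_i,r_{k-1}),
\end{equation}
where the infimum runs over the sequences of sites $x=z_0,\ldots,z_I$ as in Lemma~\ref{lem:step}(c).

\smallskip
{\bf Step 2. A subsolution.} Let
\[
\psi(t,y)=(\zeta-3\gep)t-\xi_*\sqrt{\langle y\rangle^2+\gep^2}.
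\]
In both cases (A) and (B), the derivative $\partial_y\psi$ exists, takes its values in $\cP$, and is $\gep^{-1}$-Lipschitz. We prove by induction on $0\le k\le m$ that, for every site $x\in\bbA_k$,
\begin{equation}
\label{eq:sub}
\langle y_k(x)\rangle\le\bq t_k-\frac1m\quad\Longrightarrow\quad\lambda(x,r_k)\ge K^{-1}N^{\psi(t_k,y_k(x))}.
\end{equation}
For $k=0$ the assumption never holds. Let $k\ge1$, suppose that it holds, and write $y=y_k(x)$. By Lemma~\ref{lem:step}(a) and Lemma~\ref{lem:kill}, $\lambda(x,r_k)\ge c/L\ge K^{-1}$. This is enough when $\psi(t_k,y)\le0$.

Suppose now that $\psi(t_k,y)>0$. The two upper bounds in~\eqref{eq:zetabounds} give
\[
t_k>\xi_*\gep\qquad\text{and}\qquad\langle y\rangle\le\bq t_k-\frac{3\gep t_k}{\xi_*}\le\bq t_k-3\gep^2 .
\]
Let a site $w$ be a child of $x$, and write $y'=y_{k-1}(w)$. By~\eqref{eq:child} and~\eqref{eq:m},
\[
\langle y'\rangle\le\bq t_{k-1}-\frac1m+\frac Am-3\gep^2\le\bq t_{k-1}-\frac1m .
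\]
So the induction hypothesis applies to $w$. Put $p=\partial_y\psi(t_k,y)\in\cP$. By Taylor's formula and~\eqref{eq:m},
\[
\psi(t_{k-1},y')-\psi(t_k,y)\ge-\frac{\zeta-3\gep}m+p(y'-y)-\frac{A^2}{2\gep m^2}\ge-\frac{\zeta-2\gep}m+p(y'-y).
\]
Take any sequence in~\eqref{eq:rec}, and let $\cI$ be given by Lemma~\ref{lem:step}(c). As $\lambda\ge0$,
\[
\sum_{i<I}\lambda(z_i,r_{k-1})\ge K^{-1}N^{\psi(t_k,y)}\,K^{-\zeta+2\gep}\sum_{i\in\cI}N^{p(y_{k-1}(z_i)-y)}\ge K^{-1}N^{\psi(t_k,y)}.
\]
This proves~\eqref{eq:sub}.

For $k=m$ the assumption holds, because $y_m=0$ and $\bq\ge1/m$. As $\psi(1,0)\ge\zeta-4\gep$ and $1/m\le\gep$, we obtain (1).

\smallskip
{\bf Step 3. Counting the holes.} Let $t_k\ge\rho/4$, so that $\bq t_k>1/m$ by~\eqref{eq:m}. Let $z\in\bbA$ be such that $\delta(z)>2r_k$. By Lemma~\ref{lem:step}(a), $\langle y_k(z)\rangle>\bq t_k-1/m>0$. In both cases (A) and (B), a positive value of $\langle y_k(z)\rangle$ is at most $|\Phi_{r_k,N}(z)|/L+\alpha(1-t_k)$. Therefore $|\Phi_{r_k,N}(z)|>(qt_k-\alpha-1/m)L$.

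By $\Omega_j^{(1)}$, a site $w\in r_k\Z^2$ nearest to $z$ satisfies $|\Phi_{r_k,N}(w)|\ge(qt_k-\alpha-2/m)L$. By $\Omega_j^{(2)}$, the number of such sites is at most
\[
N^{4(1-t_k)-2(qt_k-\alpha)+5/m}=N^{2(2+q)(\rho-t_k)+5/m}.
\]
This is less than one when $\rho+1/m\le t_k<\rho+2/m$, which completes the proof of (2).
\end{proof}

\section{Proof of the theorems}
\label{sec:proof}

We first check that the environment is eventually good. We then pass from annuli to squares centered at the origin, and conclude with the estimates of Section~\ref{sec:conf}.

\subsection{Environments are eventually good}

\begin{proposition}
\label{pr:good}
For every choice of $\gep$, $g_0$ and $m$, we have $\sum_j\bbP(\Omega_j^c)<\infty$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $m$. Recall that $L=jm\log2$.

{\it The event $\Omega_j^{(1)}$.} The variable $\Phi_{1,N}(0)$ has variance $L$. Its absolute value exceeds $\frac12L^{3/4}$ with probability at most $2e^{-\sqrt L/8}$, which is summable in $j$. It remains to bound by $\frac12L^{3/4}$ the following $O(N^3)$ quantities:
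\begin{itemize}
\item the variables $|h(x)-\Phi_{1,N}(x)+\Phi_{1,N}(0)|$;
\item the suprema of $|\Phi_{b_k,r_k}|$ over the squares $B(v,b_k)$, for $v\in b_k\Z^2$;
\item the suprema of $|\Phi_{r_k,N}-\Phi_{r_k,N}(w)|$ over the squares $B(w,2r_k)$, for $w\in r_k\Z^2$.
\end{itemize}
Here $x$, $v$ and $w$ range over $B(0,3LN)$. All the variances involved are $O(\log L)$, by Proposition~\ref{pr:coupling}(1), the choice of $M$ and~\eqref{eq:incr}. By~\eqref{eq:borell}, the probability of a failure is at most $CN^3\exp(-cL^{3/2}/\log L)$, which is summable.

{\it The event $\Omega_j^{(2)}$.} The sum has at most $25L^2(N/r_k)^2$ terms, each with mean at most $2(N/r_k)^2$. By Markov's inequality, the event fails with probability at most $50(m+1)L^2/K$.

{\it The event $\Omega_j^{(3)}$.} Fix $k$. By Lemma~\ref{lem:band} and scaling, a site of $b_k\Z^2$ is bad, that is not $k$-good, with a probability $\pi_j$ that tends to zero. The status of $v$ depends only on $W$ and $\eta$ above $B(v,3b_k)$. So sites at mutual distances at least $7b_k$ are independent, and any $s$ distinct sites include at least $s/169$ such sites. Hence the probability that there is a self-avoiding $*$-path of $M/8$ bad sites starting in $B(0,2LN)$ is at most
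\[
(5LN)^2\big(8\pi_j^{1/169}\big)^{M/8}\le e^{-cj^2}
\]
for $j$ large. Suppose that there is no such path. Given $z\in\bbA_0$, let $v_0$ be a nearest site of $b_k\Z^2$. No bad $*$-path crosses the annulus $\{\frac58r_k\le|v-v_0|\le\frac34r_k\}$. By planar duality, this annulus contains a nearest-neighbor circuit of good sites around $v_0$. For $M\ge32$, the circuit has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cross} and Proposition~\ref{pr:holes}}

Fix $\gep$, $g_0$ and $m$ as in Section~\ref{sec:good}. We now write $N_j$, $L_j$ and $\bbA^{(j)}$ for $N$, $L$ and $\bbA$. By the Borel--Cantelli lemma, there is almost surely an index $j_0$ such that the conclusions of Propositions~\ref{pr:LB} and~\ref{pr:UB} hold for all $j\ge j_0$. In particular $\tau\ne\emptyset$. Since $N_{j+1}=2^mN_j$ and $L_j\to\infty$, we may also assume that $\bbA^{(j)}$ and $\bbA^{(j+1)}$ intersect for $j\ge j_0$.

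For $R$ large, let $J$ be the largest index with $2L_JN_J\le R$, and let $J'$ be the smallest index with $N_{J'}\ge R$. Then $N_J=R^{1-o(1)}$ and $N_{J'}\le2^mR$. The square $B(0,R)$ is covered by a fixed bounded set and the $O(\log R)$ annuli $\bbA^{(j)}$ with $j_0\le j\le J'$.

Before time $H_R$, the walk visits $\bbA^{(J)}$ and then moves by $N_J$. So Propositions~\ref{pr:LB} and~\ref{pr:UB} give
\begin{gather*}
\lambda(0,R)\ge R^{\zeta-5\gep-o(1)},\qquad\max_{z\in B(0,R)}D(0,z)\le R^{\zeta+5\gep+o(1)},\\
R^{\rho-3/m-o(1)}\le\max_{B(0,R)}\delta\le R^{\rho+2/m+o(1)}.
\end{gather*}
When $|z|$ is large, the square in Lemma~\ref{lem:strategy} lies outside $B(0,|z|/2)$, because $\delta(z)=o(|z|)$. Hence
\[
\lambda(0,\lfloor|z|/2\rfloor)\le C(1+D(0,z)).
\]
Letting $\gep\to0$ along a sequence, so that $m\to\infty$, we obtain Theorem~\ref{thm:cross} and the first part of Proposition~\ref{pr:holes}.

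For the second part, let $r=R^{\rho-s}$ and $j_0\le j\le J'$. If $r\ge2N_j$, then $\delta\le r$ on $\bbA^{(j)}$. Otherwise, choose $k<m$ with $2r_k\le r<2r_{k+1}$. For $R$ large, uniformly in $j$,
\[
t_k\ge\frac{\log(r/2)}{\log(2^mR)}-\frac1m\ge\rho-s-\frac2m\ge\frac\rho4 .
\]
By Proposition~\ref{pr:UB}(2), the set $\{\delta>r\}\cap\bbA^{(j)}$ is covered by at most $(2^mR)^{2(2+q)(s+2/m)+5/m}$ squares of radius $r$. We sum over $j$ and let $m\to\infty$.\qed

\subsection{Conclusion: proof of Theorems~\ref{thm:surv} and~\ref{thm:loc}}

We fix an environment for which Theorem~\ref{thm:cross} and Proposition~\ref{pr:holes} hold.

\begin{proof}[Proof of Theorem~\ref{thm:surv}]
Let $R=\lceil n^\nu\rceil$, let $z$ maximize $\delta$ on $B(0,R)$, and put $r=\lceil\delta(z)\rceil=n^{\rho\nu+o(1)}$. By~\eqref{eq:strategy} and~\eqref{eq:exponents}, $F_n\le n^{\theta+o(1)}$.

Conversely, a walk that is alive at time $n$ has either survived until $H_R$, or stayed in $B(0,R)$ and hence avoided $U_r$. By Lemma~\ref{lem:forest} with $l=0$,
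\[
Z_n\le e^{-\lambda(0,R)}+C\log r\,\exp\Big(-\frac{c_1n}{r^2\log r}\Big)\le\exp\big(-n^{\theta-o(1)}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Fix a small $s>0$ and set
\[
R=\lceil n^{\nu+s}\rceil,\qquad r=\lfloor n^{\rho\nu-s}\rfloor,\qquad l=\lceil(\log n)^3\rceil,\qquad\mu=\frac{c_1}{r^2\log r}.
\]
By Theorems~\ref{thm:cross} and~\ref{thm:surv}, we have $\lambda(0,R)\ge2F_n$ and $\mu n\ge2F_n$ for $n$ large. So, conditionally on $\{\sigma>n\}$, the event $\{H_R\le n\}$ has probability at most $e^{-F_n}$. By Lemma~\ref{lem:forest}, the event that the walk avoids $U_r$ up to time $n$ has conditional probability at most $C\log n\,e^{-F_n}$. Both bounds tend to zero.

Consider next the event that, for some $1\le i\le n$, the last visit to $U_r$ up to time $n$ occurs at time $i-1$ and $|S_n-S_i|\ge2rl$. We apply the Markov property at time $i$, then Lemmas~\ref{lem:forest} and~\ref{lem:spectral}. The conditional probability of this event is at most
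\[
\sum_{i=1}^n\frac{Z_i}{Z_n}\,C\log r\;e^{-\mu(n-i)-c_1l/\log r}\le Cn^2\log n\;e^{-c_1(\log n)^2}.
\]
Thus, with conditional probability tending to one, the walk stays in $B(0,R)$ and ends within distance $2rl+1$ of $U_r\cap B(0,R)$.

For $n$ large, $R^{\rho-2s/\nu}\le r$. By Proposition~\ref{pr:holes}, the set $U_r\cap B(0,R)$ is covered by at most $n^{Cs}$ squares of radius $r$, each of which meets it. Let $\cU_n$ be the union of the concentric squares of radius $n^{\rho\nu}$. Since $r+2rl+1\le n^{\rho\nu}$, this set contains $S_n$ with conditional probability tending to one. By Proposition~\ref{pr:holes} again, every $x\in U_r$ satisfies $|x|\ge n^{\nu-s/\rho-o(1)}$, which is much larger than $n^{\rho\nu}$ if $s$ is small. Taking $s$ small in terms of $\gep$ gives~\eqref{eq:loc} and the stated properties of $\cU_n$.

Finally, $\cU_n$ contains at most $Cn^{2\rho\nu+\gep}$ sites and $\gep$ is arbitrary, which gives the lower bound in~\eqref{eq:fav}. The upper bound follows from~\eqref{eq:spectral}, because $F_n/n=n^{-2\rho\nu+o(1)}$.
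\end{proof}

\appendix

\section{Proof of Proposition~\ref{pr:coupling}}
\label{app}

{\bf Step 1. Fourier multipliers.} We use the Fourier transform $\hat f(u)=\int e^{-iu\cdot z}f(z)\,\dd z$, so that $\hat\omega_t(u)=t^{1/2}\hat\omega(tu)$. Since $\omega$ is radial and $\int\omega^2=1$, Plancherel's formula gives
\begin{equation}
\label{eq:calderon}
\int_0^\infty\hat\omega_t(u)^2\,\dd t=\frac{2\pi}{\|u\|^2}.
\end{equation}
Let $\fm$ be a real even function on $\R^2$ such that
\begin{equation}
\label{eq:mult}
|\fm(u)-1|\le C\|u\|,\qquad|\fm(u)|\le C(1+\|u\|)^{-1/2}.
\end{equation}
Let $\omega_t^\fm\in L^2(\R^2)$ have Fourier transform $\fm\hat\omega_t$, and define
\begin{align*}
X(z)&=\int_0^\infty\!\!\int\big(\omega_t^\fm(z-w)-\omega_t^\fm(-w)\big)\,W(\dd w,\dd t),\\
Y(z)&=\int_0^\infty\!\!\int\big(\omega_t^\fm-\ind_{\{t>1\}}\omega_t\big)(z-w)\,W(\dd w,\dd t),\\
\Delta_T(z)&=\int_T^\infty\!\!\int\big(\omega_t(z-w)-\omega_t(-w)\big)\,W(\dd w,\dd t).
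\end{align*}
By~\eqref{eq:calderon},
\begin{equation}
\label{eq:varX}
\bbE\big[(X(z)-X(z'))^2\big]=\frac1{2\pi}\int|1-e^{iu\cdot(z-z')}|^2\,\frac{\fm(u)^2}{\|u\|^2}\,\dd u .
\end{equation}
The field $Y$ is stationary. Its spectral density is a constant multiple of
\[
\fm(u)^2\int_0^1t\,\hat\omega(tu)^2\,\dd t+(\fm(u)-1)^2\int_1^\infty t\,\hat\omega(tu)^2\,\dd t\le\frac C{(1+\|u\|)^3},
\]
where we used~\eqref{eq:mult} and the rapid decay of $\hat\omega$. Hence $Y$ has finite variance and $\bbE[(Y(z)-Y(z'))^2]\le C|z-z'|$. The field $\Delta_T$ vanishes at $0$, and its increments satisfy~\eqref{eq:incr} with $a=T$. In particular $\bbE[\Delta_T(z)^2]\le C\log(2+|z|/T)$.

\smallskip
{\bf Step 2. The discrete field.} The function
\[
\fm(u)=\frac{\|u\|\,\ind_{[-\pi,\pi]^2}(u)}{\sqrt{4-2\cos u_1-2\cos u_2}}
\]
satisfies~\eqref{eq:mult}. By~\eqref{eq:gff} and~\eqref{eq:varX}, the restriction of $X$ to $\Z^2$ has the law of $h$. Comparing the integrands gives
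\[
X(x)-\Phi_{1,T}(x)+\Phi_{1,T}(0)=\Delta_T(x)+Y(x)-Y(0).
\]
This proves (1).

\smallskip
{\bf Step 3. Circle averages.} To a test function $f$ with mean zero, associate the variable $\int_0^\infty\!\int(f*\omega_t)(w)\,W(\dd w,\dd t)$. By~\eqref{eq:calderon}, its variance is
\[
\frac1{2\pi}\int\frac{|\hat f(u)|^2}{\|u\|^2}\,\dd u=\iint f(z)f(z')\log\frac1{\|z-z'\|}\,\dd z\,\dd z' .
\]
This defines a whole-plane Gaussian free field modulo constants. Let $G_T(z)$ be its average on the circle of radius $1$ around $z$, minus its average on the circle of radius $T$ around $0$. By scale invariance, $G_T(T\,\cdot)$ has the law of $\mathbf h_{1/T}$.

Averaging on a unit circle corresponds to the Bessel multiplier $\fm(u)=J_0(\|u\|)$, which satisfies~\eqref{eq:mult}. Comparing the integrands again gives
\[
G_T(z)-\Phi_{1,T}(z)=Y(z)+\Delta_T(z)-\int_0^\infty\!\!\int\big(\omega_t^{\fm(T\cdot)}-\ind_{\{t>T\}}\omega_t\big)(-w)\,W(\dd w,\dd t).
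\]
By scaling, the last integral has the law of $Y(0)$. By~\eqref{eq:borell}, the supremum of $|\Delta_T|$ on $B(0,2T)$ is tight. By~\eqref{eq:borell} and a union bound over unit squares, the supremum of $|Y|$ on $B(0,2T)$ is at most $C\sqrt{\log T}$ with probability tending to one. This proves (2).\qed

\end{document}
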